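\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{Defn}{Definition}
\newtheorem*{Example}{Example}
\newtheorem*{Notation}{Notation}

\newcommand{\one}{\mathbf{1}}
\newcommand{\ph}{\varphi}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[Hyperfinite subfactors and property (T)]{A graph planar algebra construction of hyperfinite subfactors with property (T) standard invariant}
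\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The published examples of infinite-depth hyperfinite subfactors whose standard invariant has property (T) are built from groups. We construct infinitely many which are not. The smallest has index $9+4\sqrt5$ and is a composition of three $A_4$ subfactors. Even up to Morita equivalence, its bimodule category has no infinite piece coming from a group or from a $q$-deformed Lie group. We obtain the standard invariant as the flat part of the graph planar algebra of an infinite weighted graph. A spectral gap forces the weights to be square summable, and this lets us realize the flat part in the hyperfinite II$_1$ factor.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A subfactor $N\subset M$ of finite index \cite{Jones83} generates a tensor category of bimodules, which is recorded by its standard invariant. Popa \cite{Popa95} proved that every abstract standard invariant belongs to some subfactor. His construction uses amalgamated free products, and the factors can be taken to be $L(\mathbb F_\infty)$ \cite{PS}. It is a much harder problem to decide which invariants belong to subfactors of the hyperfinite II$_1$ factor $R$; see \cite[\S6.3]{Popa23}. The amenable ones do \cite{Popa94,Popa99}. Recently, new Temperley-Lieb invariants have been realized in $R$ \cite{Kitamura}, and every number $\geq16$ has been shown to be the index of an irreducible subfactor of $R$ \cite{halfline}.

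At the opposite extreme from amenability is property (T), which Popa defined for standard invariants in \cite{Popa99}. The first infinite-depth examples are due to Bisch and Popa \cite{BP}. They are compositions $R^H\subset R\subset R\rtimes K$ in the sense of Bisch and Haagerup \cite{BH}, where the finite groups $H$ and $K$ generate a Kazhdan group. Later examples come from totally disconnected groups \cite{AV}, and from quantum groups of Kac type attached to triangle presentations \cite{VV}. In all of these the even bimodules have integer dimensions. A second source is the $q$-deformation of a compact Lie group of higher rank \cite{Arano,PV,CJones}; the subfactors given in those papers are not hyperfinite. As far as we know, every published hyperfinite example comes from a group, where one can use the fact that every locally compact second countable group has an outer action on $R$. This leaves the question of whether $R$ has any other infinite-depth subfactors with property (T) standard invariant.

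In this paper we show that it does. The precise result is Theorem \ref{main}. Its smallest case is a chain of hyperfinite II$_1$ factors
$$N\subset P\subset Q\subset M,$$
each of index $4\cos^2(\pi/5)$ in the next, such that $N\subset M$ is irreducible, has infinite depth, and has a standard invariant with property (T). Its fusion algebra is the affine Hecke algebra of type $\tilde A_2$. There is a similar subfactor for every connected graph with norm in $[2,\sqrt5)$. None of these invariants comes from either of the two sources above.

Like Jones \cite{Jones01} for $E_6$ and $E_8$, and Peters \cite{Peters} for the Haagerup subfactor, we write down a generator inside a graph planar algebra, from which positivity is inherited. We control what it generates using Ocneanu's flatness \cite{Ocneanu}. The finite piece we start from is the fusion category of rank six generated by two Fibonacci objects satisfying the braid relation. That category is already known, from the work of Izumi, Morrison and Penneys \cite{IMP} and Liu \cite{Liu}; see also Edie-Michell \cite{EM}, who studies categories generated by several Fibonacci objects. We verify directly everything we need about it.

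To reach the hyperfinite factor, we work on the Cayley graph of a Coxeter group with weights that \emph{decrease} with word length. This imitates the theorem of R\'emy \cite{Remy} and Carbone and Garland \cite{CG} that Kac-Moody groups over large finite fields give lattices acting on buildings. Commuting squares over infinite graphs with square summable weights go back to Haagerup and Schou \cite{Schou}; see also \cite[\S6]{NP}. We prove a version of Ocneanu's compactness theorem for ours. Another extension of that theorem is given in \cite{DGGJ}. The spectral gap comes from the angle criterion of Dymara and Januszkiewicz \cite{DJ} and Kassabov \cite{Kassabov}.

Section \ref{background} fixes notation and recalls the results we quote. In Section \ref{generator} we state the main theorem and define a connection and a generator $B$. In Section \ref{flatness} we prove that $B$ is flat and compute the fusion rules. Section \ref{gap} contains the spectral gap, which gives both property (T) and square summability. Section \ref{hyperfinite} builds the hyperfinite subfactor, and Section \ref{others} compares it with the earlier examples.

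\section{Background}\label{background}

Throughout, $\ph=\frac{1+\sqrt5}{2}$. A \emph{unitary tensor category} is a rigid C$^*$-tensor category with simple unit $\one$.

\subsection{The Fibonacci category}

The Fibonacci category $\cF$ is the even part of the $A_4$ subfactor. Its simple objects are $\one$ and $\tau$, with $d(\tau)=\ph$. There are isometries $r:\one\to\tau\otimes\tau$ and $v:\tau\to\tau\otimes\tau$ with $rr^*+vv^*=1$.

We use $r$, $v$ and the unit isomorphisms as bases of the multiplicity spaces. With the usual choice of $r$ and $v$, the associator of three simple objects is then $1$ on every one-dimensional multiplicity space. The only other non-zero space is $\Hom(\tau,\tau\otimes\tau\otimes\tau)$, where the associator is
$$F=\begin{pmatrix}\ph^{-1}&\ph^{-1/2}\\ \ph^{-1/2}&-\ph^{-1}\end{pmatrix}.$$
Here the intermediate object $\one$ is listed first. Note that $F=F^*=F^{-1}$.

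\subsection{Coxeter groups}

Let $G$ be a finite connected simple graph with vertex set $S$, and let $\|G\|$ be the norm of its adjacency matrix. The Coxeter group $W$ is generated by involutions $s\in S$, with $sts=tst$ if $s$ and $t$ are adjacent and $st=ts$ otherwise. We call these the \emph{braid relations}. Write $\ell$ for word length, and $W_J$ for the subgroup generated by $J\subset S$. The group $W$ is infinite exactly when $\|G\|\geq2$.

We use the following standard facts \cite[Chapters 1 and 2]{GP}. Any two reduced words for an element are related by braid relations (Matsumoto's theorem). Each coset $W_Jx$ has a unique shortest element. If $x$ is that element, then $\ell(gx)=\ell(g)+\ell(x)$ for $g\in W_J$. Moreover, for $t\in S$, either $xt$ is shortest in $W_Jxt$ or $xt=sx$ for some $s\in J$ (Deodhar's lemma).

\begin{Lemma}\label{cosets}
Suppose $W_J$ is finite and $t\in S$. Every double coset $W_JxW_{\{t\}}$ has a longest element $x_0$, and one of the following holds.
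\begin{enumerate}
\item[(a)] The elements $gx_0t^j$, for $g\in W_J$ and $j=0,1$, are distinct, and $\ell(gx_0t^j)=\ell(x_0)-\ell(g)-j$.
\item[(b)] $x_0t=sx_0$ for some $s\in J$, and $\ell(gx_0)=\ell(x_0)-\ell(g)$ for $g\in W_J$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Take $x$ of minimal length in the double coset. Let $w_J$ be the longest element of $W_J$, so that $\ell(gw_J)=\ell(w_J)-\ell(g)$ and $w_JJw_J=J$. In the first case of Deodhar's lemma, (a) holds with $x_0=w_Jxt$. In the second, (b) holds with $x_0=w_Jx$.
\end{proof}

\subsection{The planar algebra of a colored graph}

Give $x\in W$ the weight
$$\lambda(x)=\ph^{-\ell(x)}.$$
Each pair $\{x,sx\}$ has a \emph{light} and a \emph{heavy} element, and their weights have ratio $\ph$. The same is true of each pair $\{x,xt\}$.

\begin{Defn}
The graph $\Gamma_s$ has vertex set $W$. For each pair $\{x,sx\}$ it has one edge joining the two elements and one loop at the heavy element. The graph $\Gamma'_t$ is defined in the same way from the pairs $\{x,xt\}$.
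\end{Defn}

Let $\cM$ be the category of finite-dimensional $W$-graded Hilbert spaces. We write its objects as $y=\bigoplus_xK_x\otimes x$, and the set of $x$ with $K_x\neq0$ is the \emph{support} of $y$. Let $L_s$ and $R_t$ be the functors on $\cM$ which send a vertex to the direct sum of its neighbors in $\Gamma_s$ and in $\Gamma'_t$ respectively.

If we identify the light and heavy elements of a pair with $\one$ and $\tau$, then $L_s$ becomes $\tau\otimes-$ on each pair $\{x,sx\}$, and $R_t$ becomes $-\otimes\tau$ on each pair $\{x,xt\}$. The edges correspond to the basis vectors fixed above.

For a word $\omega=s_1\cdots s_k$, put $L_\omega=L_{s_1}\cdots L_{s_k}$. The space $\Hom(x',L_\omega x)$ has an orthonormal basis of paths from $x$ to $x'$ with successive colors $s_k,\dots,s_1$.

\begin{Defn}
A \emph{field} $f:L_\omega\to L_{\omega'}$ is a natural transformation. Equivalently, it is an arbitrary family of morphisms $f_x:L_\omega x\to L_{\omega'}x$, $x\in W$.
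\end{Defn}

A field assigns a number to each closed loop made of an $\omega$-path and an $\omega'$-path. So fields form the box spaces of the graph planar algebra \cite{Jones00} of the colored graph $\bigcup_s\Gamma_s$. For example, tensoring with $r$ and $v$ on each pair $\{x,sx\}$ gives fields
$$r_s:\id\to L_sL_s,\qquad v_s:L_s\to L_sL_s.$$

\begin{Notation}
For $g\in\End(y)$ put $\Tr_y(g)=\sum_x\lambda(x)\Tr(g|_{K_x})$. For $y\neq0$, let $\tr_y=\Tr_y/\Tr_y(1)$.
\end{Notation}

On each pair, $\Tr$ is a multiple of the categorical trace of $\cF$. Therefore
\begin{equation}\label{markov}
\Tr_{L_sy}(L_sg)=\ph\Tr_y(g)=\Tr_{R_ty}(R_tg),
\end{equation}
and for $h\in\End(L_sy)$,
\begin{equation}\label{partial}
\tr_y\big(r_s^*L_s(h)r_s\big)=\tr_{L_sy}(h).
\end{equation}

\subsection{Property (T)}\label{T}

We quote three things from Popa and Vaes \cite[\S\S4--5]{PV}. They concern the \emph{cp-multipliers} of a unitary tensor category, which are certain functions $\psi$ on its simple objects.
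\begin{itemize}
\item For every cp-multiplier, $\alpha\mapsto d(\alpha)\psi(\alpha)$ extends to a positive functional on the fusion $*$-algebra.
\item The category has property (T) if every net of cp-multipliers which converges to $1$ pointwise converges uniformly.
\item The standard invariant of an extremal subfactor has property (T) if and only if the category of $M$-$M$ bimodules it generates does.
\end{itemize}
Irreducible subfactors are extremal.

\section{A connection, and a generator $B$}\label{generator}

Here is our main result.

\begin{Theorem}\label{main}
Suppose $2\leq\|G\|<\sqrt5$, and let $w\in W$ have a reduced word which uses every element of $S$. Then there is an irreducible inclusion $N\subset M$ of hyperfinite II$_1$ factors with the following properties.
\begin{enumerate}
\item It is a composition of $\ell(w)$ subfactors of index $\ph^2$.
\item The irreducible $N$-$N$ bimodules it generates can be labelled $\rho_x$, $x\in W$, in such a way that $d(\rho_x)=\ph^{\ell(x)}$ and
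\begin{equation}\label{hecke}
\rho_s\otimes\rho_x\cong\begin{cases}\rho_{sx}&\text{if }\ell(sx)>\ell(x),\\ \rho_{sx}\oplus\rho_x&\text{if }\ell(sx)<\ell(x).\end{cases}
\end{equation}
In particular it has infinite depth.
\item Its standard invariant has property (T).
\item Let $\cD$ be a unitary tensor category Morita equivalent to this category of bimodules. Then only finitely many simple objects of $\cD$ have rational dimension. Also, $\cD$ has no full subcategory equivalent to $\Rep(K_q)$ for a compact connected simple Lie group $K$ and $q>0$.
\end{enumerate}
\end{Theorem}

\begin{Example}
If $G$ is a triangle and $w$ is the product of the three generators, the index is $\ph^6=9+4\sqrt5$. The theorem applies to all the affine diagrams $\tilde A_n$ ($n\geq2$), $\tilde D_n$ and $\tilde E_n$, which have norm $2$. It also applies to every three-legged star which is not a Dynkin diagram, since three-legged stars have norm less than $3/\sqrt2$.
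\end{Example}

Parts (1)--(3) are proved at the end of Section \ref{hyperfinite}, and part (4) in Section \ref{others}. The bound on $\|G\|$ is not used until Section \ref{gap}.

We begin by making the left and right functors commute. Apply Lemma \ref{cosets} with $J=\{s\}$. A double coset of type (a) has four elements. It is a copy of $\cF\boxtimes\cF$, with $L_s$ acting on the first factor and $R_t$ on the second. A double coset of type (b) has two elements. It is a copy of $\cF$, with $L_s=\tau\otimes-$ and $R_t=-\otimes\tau$.

\begin{Defn}
The \emph{connection} is the unitary $u_{s,t}:L_sR_t\to R_tL_s$ which is the identity on double cosets of type (a) and the associator on those of type (b).
\end{Defn}

The connection can be described using only the weighted graphs. If there is one path from $x$ to $x'$ on each side, it sends the one to the other. If there are two, it acts by $F$, with the path through the light vertex listed first. We extend it to words by
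$$u_{\omega\omega',t}=(u_{\omega,t}L_{\omega'})\circ(L_\omega u_{\omega',t}).$$

\begin{Defn}
A field $f:L_\omega\to L_{\omega'}$ is \emph{flat for $R_t$} if
$$u_{\omega',t}\circ(fR_t)=(R_tf)\circ u_{\omega,t}.$$
It is \emph{flat} if this holds for every $t\in S$.
\end{Defn}

Flat fields are closed under linear combinations, composition, adjoints, and the operations $f\mapsto L_sf$ and $f\mapsto fL_s$.

Our generator is defined one coset at a time. When $W_J$ is finite, let $\cM_J$ be the category obtained by repeating the constructions above for the group $W_J$, but with the weights $\ph^{+\ell(g)}$. We call it the \emph{model}. It has functors $L_s,R_s$ for $s\in J$, and a connection given by the same rule. If $x_0$ is the longest element of a coset $W_Jx$, then $g\mapsto gx_0$ identifies the graphs $\Gamma_s$, $s\in J$, on the model with those on the coset. So a field on the model can be copied to every coset. We call the resulting field on $\cM$ its \emph{extension}.

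\begin{Defn}
Let $J=\{a,b\}$. If $a$ and $b$ are not adjacent, then $B_{ab}:L_aL_b\to L_bL_a$ is the field on $\cM_J$ which sends each path to the unique path with the same endpoints.

If $a$ and $b$ are adjacent, put $w_0=aba=bab$. Then
$$B_{ab}:L_aL_bL_a\to L_bL_aL_b$$
sends each path to the unique path with the same endpoints, unless both endpoints are $w_0$. In that case there are two paths on each side, one which leaves $w_0$ and one which consists of three loops. On these, taken in this order, $B_{ab}$ acts by $F$.
\end{Defn}

The path counts in this definition are checked in the proofs of Lemmas \ref{fourbox} and \ref{sixbox}. Given them, $B_{ab}$ is unitary, and $B_{ab}^*=B_{ba}$ because $F=F^*$.

\section{Flatness of $B$}\label{flatness}

Although $W$ is infinite, flatness of $B$ only has to be checked on a square and a hexagon.

\subsection{Reduction to the model}

\begin{Lemma}\label{local}
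If a field on $\cM_J$ is flat for every $R_s$ with $s\in J$, then its extension to $\cM$ is flat.
\end{Lemma}

\begin{proof}
Fix $t\in S$. The flatness equation for $R_t$ splits over the double cosets $W_JxW_{\{t\}}$, so we use Lemma \ref{cosets}.

A double coset of type (a) is a copy of $\cM_J\boxtimes\cF$. The functors $L_s$ and the field act on the first factor, $R_t$ acts on the second, and the connection is the identity. So the equation holds.

On a double coset of type (b) we have $(gx_0)t=(gs)x_0$. The identification with the model therefore carries $\Gamma'_t$ to $\Gamma'_s$, and preserves ratios of weights. Since the connection is determined by the weighted graphs, the equation becomes flatness for $R_s$ on the model.
\end{proof}

\subsection{One color, and two commuting colors}

\begin{Lemma}\label{fourbox}
The fields $r_s$ and $v_s$ are flat. So is the extension of $B_{ab}$ when $a$ and $b$ are not adjacent.
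\end{Lemma}

\begin{proof}
For $J=\{s\}$ the model is $\cF$ and the connection is the associator. Any morphism between tensor powers of $\tau$ gives a flat field, by naturality and coherence of the associator.

For non-adjacent $a,b$ the model is $\cF\boxtimes\cF$. Both $L_aL_b$ and $L_bL_a$ equal $(\tau\otimes-)\boxtimes(\tau\otimes-)$, which is multiplicity free, and $B_{ab}$ is the identity of this functor. Both $u_{ab,a}$ and $u_{ba,a}$ are the associator in the first factor, so $B_{ab}$ is flat for $R_a$. The same holds for $R_b$. Now apply Lemma \ref{local}.
\end{proof}

\subsection{Two adjacent colors}

\begin{Lemma}\label{sixbox}
If $a$ and $b$ are adjacent, the extension of $B_{ab}$ is flat.
\end{Lemma}

\begin{proof}
We first check flatness for $R_b$ on the model. Split the six vertices into the pairs
$$\{1,b\},\qquad\{a,ab\},\qquad\{ba,w_0\},$$
with the light element listed first. This identifies $\cM_J$ with $\cF^{\oplus3}$ and $R_b$ with $-\otimes\tau$. The left functors become left multiplication by matrices of objects of $\cF$:
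$$L_a=\begin{pmatrix}0&\one&0\\ \one&\one&0\\0&0&\tau\end{pmatrix},\qquad
L_b=\begin{pmatrix}\tau&0&0\\0&0&\one\\0&\one&\one\end{pmatrix}.$$
The entries $\one$ come from four-element double cosets, where the connection is the identity. The entries $\tau$ come from two-element double cosets, where it is the associator. So for every word in $a$ and $b$, the connection with $R_b$ is the associativity isomorphism. It follows that any matrix of morphisms of $\cF$ defines a field which is flat for $R_b$.

Multiplying the matrices gives
$$L_aL_bL_a=\begin{pmatrix}0&0&\tau\\0&\tau&\tau\\ \tau&\tau&\tau\otimes\tau\end{pmatrix},\qquad
L_bL_aL_b=\begin{pmatrix}0&0&\tau\\0&\tau&\tau\\ \tau&\tau&\one\oplus\tau\end{pmatrix}.$$
This confirms the path counts in the definition of $B_{ab}$. In the corner entry $\one\oplus\tau$, the summand $\one$ is the route which visits the second pair, and the summand $\tau$ is the route which stays in the third pair.

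Consider the matrix of morphisms which is $(r^*,v^*):\tau\otimes\tau\to\one\oplus\tau$ in the corner and the identity in the other entries. We compute it in the path bases. Away from the corner, each path goes to the unique path with the same endpoints. In the corner, starting from the vertex $n\in\{\one,\tau\}$, we get the matrix of the associator $\tau\otimes(\tau\otimes n)\to(\tau\otimes\tau)\otimes n$. This is $1$ unless both endpoints are $\tau$, that is, $w_0$. In that case it is $F$, and on both sides the label $\one$ marks the path which leaves $w_0$. So this field is $B_{ab}$, which is therefore flat for $R_b$.

Exchanging the names $a$ and $b$, we see that $B_{ba}$ is flat for $R_a$. Hence so is its adjoint $B_{ab}$. Lemma \ref{local} finishes the proof.
\end{proof}

\subsection{Fusion rules}

\begin{Lemma}\label{onevertex}
A flat field which vanishes at one vertex is zero.
\end{Lemma}

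\begin{proof}
If $f_x=0$, flatness gives $f_{R_tx}=0$. Since $xt$ is a summand of $R_tx$, we get $f_{xt}=0$. The elements $t\in S$ generate $W$.
\end{proof}

Thus the spaces of flat fields are finite dimensional, evaluation at a vertex is a faithful $*$-functor, and the flat endomorphisms of the identity functor are the scalars. Let $\cC$ be the category of the functors $L_\omega$ and flat fields, completed under direct sums and subobjects. The fields $r_s$ make each $L_s$ self-dual, so $\cC$ is a unitary tensor category.

For $x\in W$, let $\rho_x=L_\omega$, where $\omega$ is a reduced word for $x$. By Matsumoto's theorem and the flat unitaries $B_{ab}$, its isomorphism class in $\cC$ does not depend on $\omega$.

\begin{Theorem}\label{fusion}
The objects $\rho_x$ are simple and pairwise non-isomorphic, and every simple object of $\cC$ is isomorphic to one of them. They satisfy \eqref{hecke}, and $d(\rho_x)=\ph^{\ell(x)}$.
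\end{Theorem}

\begin{proof}
The fields $r_s,v_s$ give $\rho_s\otimes\rho_s\cong\one\oplus\rho_s$. If $\ell(sx)>\ell(x)$, then \eqref{hecke} holds by definition. Otherwise $\rho_x\cong\rho_s\otimes\rho_{sx}$, and \eqref{hecke} follows. So every $L_\omega$ is a direct sum of objects $\rho_x$.

Next let $x=s_1\cdots s_k\neq1$ be reduced, and apply $\rho_x$ to the vertex $x^{-1}$. This vertex is light for $s_k$, so $L_{s_k}$ sends it to the single vertex $s_{k-1}\cdots s_1$. That vertex is light for $s_{k-1}$, and so on. Hence $\rho_x(x^{-1})$ is the single vertex $1$. Every field $\id\to\rho_x$ must then vanish at $x^{-1}$, so $\Hom_\cC(\one,\rho_x)=0$ by Lemma \ref{onevertex}.

We now show that $h(x,x')=\dim\Hom_\cC(\rho_x,\rho_{x'})$ equals $\delta_{x,x'}$, by induction on $\ell(x)$. The case $x=1$ is done. Suppose it holds for $x$, and $\ell(sx)>\ell(x)$. By Frobenius reciprocity,
$$h(sx,x')=\dim\Hom_\cC(\rho_x,\rho_s\otimes\rho_{x'}).$$
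This is $h(x,sx')$, plus $h(x,x')$ when $\ell(sx')<\ell(x')$. In the latter case $x'\neq x$, so the extra term is zero. Thus $h(sx,x')=\delta_{sx,x'}$.

Finally $d(\rho_s)^2=1+d(\rho_s)$, so $d(\rho_s)=\ph$, and dimension is multiplicative.
\end{proof}

\section{A spectral gap}\label{gap}

From now on $\|G\|<\sqrt5$. Let $(c_s)_{s\in S}$ be a positive Perron-Frobenius eigenvector of $G$, and put
$$\gamma=\Big(1-\frac{\|G\|}{\sqrt5}\Big)\min_sc_s>0.$$
The next lemma is a form of the angle criterion of \cite{DJ,Kassabov}. We prove it with the inequality for two projections used in \cite{FNW}.

\begin{Lemma}\label{gaplemma}
Let $d\geq\ph$. Let $T_s$, $s\in S$, be self-adjoint operators on a Hilbert space which satisfy the braid relations and $(T_s-d)(T_s+d^{-1})=0$. Let $p_s$ be the projection onto $\ker(T_s+d^{-1})$, and let $\Delta=\sum_sc_sp_s$. Then the spectrum of $\Delta$ lies in $\{0\}\cup[\gamma,\infty)$, and $\ker\Delta=\bigcap_s\ker(T_s-d)$.
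\end{Lemma}

\begin{proof}
Put $\kappa=d+d^{-1}\geq\sqrt5$, so that $T_s=d-\kappa p_s$. If $s\neq t$ are not adjacent, then $p_s$ and $p_t$ commute, so $p_sp_t+p_tp_s\geq0$.

If they are adjacent, expanding the braid relation gives
$$p_sp_tp_s-p_tp_sp_t=\kappa^{-2}(p_s-p_t).$$
Hence $(p_s-p_t)^3=(1-\kappa^{-2})(p_s-p_t)$. Any two projections satisfy $(p_s-p_t)^2+(p_s+p_t-1)^2=1$, so the spectrum of $p_s+p_t$ lies in $\{0,1\pm\kappa^{-1},2\}$. Therefore
$$p_sp_t+p_tp_s=(p_s+p_t)^2-(p_s+p_t)\geq-\kappa^{-1}(p_s+p_t).$$
Adding these inequalities, we get
$$\Delta^2\geq\sum_sc_s\Big(c_s-\kappa^{-1}\sum_{t\sim s}c_t\Big)p_s
=\Big(1-\frac{\|G\|}{\kappa}\Big)\sum_sc_s^2p_s\geq\gamma\Delta.$$
Since $\Delta\geq0$, this gives the claim about the spectrum. The claim about the kernel holds because every $c_s$ is positive.
\end{proof}

\begin{Corollary}\label{hasT}
The category $\cC$ has property (T).
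\end{Corollary}

\begin{proof}
Let $\psi$ be a cp-multiplier, and let $(\pi,\xi)$ be the GNS representation of the associated positive functional on the fusion algebra. Thus $\psi(\rho_x)=\ph^{-\ell(x)}\langle\pi(\rho_x)\xi,\xi\rangle$. Each $\pi(\rho_s)$ is symmetric and satisfies $\pi(\rho_s)^2=1+\pi(\rho_s)$, so it has norm at most $\ph$. Hence $\|\pi(\rho_x)\|\leq\ph^{\ell(x)}$, and Lemma \ref{gaplemma} applies with $d=\ph$.

The space $\ker\Delta$ reduces $\pi$, and $\rho_x$ acts on it by $\ph^{\ell(x)}$. Let $\xi'$ be the component of $\xi$ orthogonal to it. For every $x$,
$$|\psi(\rho_x)-\psi(\one)|\leq2\|\xi'\|^2\leq\frac2\gamma\langle\Delta\xi,\xi\rangle
=\frac{2\ph}{\sqrt5\,\gamma}\sum_sc_s\big(\psi(\one)-\psi(\rho_s)\big).$$
So pointwise convergence to $1$ implies uniform convergence.
\end{proof}

The gap is uniform in $d$, and this has a second consequence.

\begin{Corollary}\label{summable}
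$\sum_{x\in W}\lambda(x)^2<\infty$.
\end{Corollary}

\begin{proof}
For $d\geq\ph$, let $T_s$ act on $\ell^2(W)$ by the matrix
$$\begin{pmatrix}0&1\\1&d-d^{-1}\end{pmatrix}$$
on each pair $\{x,sx\}$, with the light element first. On a coset of $W_{\{s,t\}}$, identified with the model, $T_s$ and $T_t$ give the regular representation of the Hecke algebra of $W_{\{s,t\}}$. So they satisfy the braid relations, and Lemma \ref{gaplemma} applies. Write $\Delta_d$ for the resulting operator. It is norm continuous in $d$.

A function on $W$ satisfies $T_s\xi=d\xi$ for all $s$ exactly when it is a multiple of $x\mapsto d^{-\ell(x)}$. Thus $\ker\Delta_d\neq0$ if and only if $\sum_xd^{-2\ell(x)}<\infty$. This is the case when $d^2>|S|$.

Fix a continuous function $\chi$ with $\chi(0)=1$ which vanishes on $[\gamma,\infty)$. The projection onto $\ker\Delta_d$ is $\chi(\Delta_d)$, so it is norm continuous on $[\ph,\infty)$. A continuous path of projections which is non-zero somewhere is non-zero everywhere. In particular it is non-zero at $d=\ph$.
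\end{proof}

\section{The flat fields give a hyperfinite subfactor}\label{hyperfinite}

We now use the right functors to build hyperfinite algebras, and the left functors to include them in one another. Put
$$X=\id\oplus\bigoplus_{t\in S}R_t,\qquad\delta=1+|S|\ph.$$
By \eqref{markov}, $X$ multiplies $\Tr$ by $\delta$. The connection gives a unitary $u:L_\omega X\to XL_\omega$, which is the identity on the summand $\id$. Iterating it gives $u^{(n)}:L_\omega X^n\to X^nL_\omega$, where
$$u^{(n+1)}_y=X(u^{(n)}_y)\circ u_{X^ny}.$$

\begin{Defn}
For a non-zero object $y$ of $\cM$, the maps $g\mapsto X(g)$ give trace-preserving inclusions
$$\End(y)\subset\End(Xy)\subset\End(X^2y)\subset\cdots.$$
Let $\cA(y)$ be the von Neumann algebra generated by their union in the GNS representation of the trace.
\end{Defn}

For $g\in\End(X^ny)$, put $\iota_\omega(g)=u^{(n)}L_\omega(g)u^{(n)*}\in\End(X^nL_\omega y)$. By naturality of $u$, we have $\iota_\omega(Xg)=X(\iota_\omega g)$. By \eqref{markov}, $\iota_\omega$ preserves the normalized traces. So it extends to an inclusion
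$$\cA(y)\subset\cA(L_\omega y).$$
The definition of the connection for words gives $\iota_\omega\iota_{\omega'}=\iota_{\omega\omega'}$.

\subsection{Compactness}

For finite graphs, the following is Ocneanu's compactness theorem \cite{JS}. Our graph is infinite, and Corollary \ref{summable} takes the place of finiteness.

\begin{Theorem}\label{compactness}
For every non-zero $y$ and every word $\omega$, the map $f\mapsto f_y$ is an isomorphism from $\End_\cC(L_\omega)$ onto $\cA(y)'\cap\cA(L_\omega y)$.
\end{Theorem}

\begin{proof}
Write $L=L_\omega$. The map is injective by Lemma \ref{onevertex}. If $f$ is flat, then $X^n(f_y)=u^{(n)}f_{X^ny}u^{(n)*}$. This commutes with $\iota_\omega(\End(X^ny))$, by naturality of $f$. So $f_y$ is in the relative commutant. It remains to prove surjectivity.

\emph{Step 1: an averaging operator.} Let $\cH$ be the Hilbert space of fields $f:L\to L$ for which
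$$\|f\|^2=\sum_x\lambda(x)^2\tr_{Lx}(f_x^*f_x)<\infty.$$
Define $\cK$ in the same way, with $XL$ in place of $L$. Define $j_0,j_1:\cH\to\cK$ by
$$(j_0f)_x=u_xf_{Xx}u_x^*,\qquad(j_1f)_x=X(f_x).$$
A field $f\in\cH$ is flat exactly when $j_0f=j_1f$.

The map $j_1$ is an isometry by \eqref{markov}. Let $X_{xx'}$ be the multiplicity of $x'$ in $Xx$. This matrix is symmetric, and $\sum_xX_{xx'}\lambda(x)=\delta\lambda(x')$. Therefore
$$\|j_0f\|^2=\sum_{x,x'}\lambda(x)^2\,\frac{X_{xx'}\lambda(x')}{\delta\lambda(x)}\,\tr_{Lx'}(f_{x'}^*f_{x'})=\|f\|^2,$$
so $j_0$ is an isometry too.

Let $P=j_1^*j_0$. At each vertex, $j_1^*$ is the trace-preserving conditional expectation $\End(XLx)\to\End(Lx)$. So $(Pf)_x$ depends only on the values of $f$ on the support of $Xx$. If $Pf=f$, then $\langle j_0f,j_1f\rangle=\|f\|^2$, so $j_0f=j_1f$ and $f$ is flat.

Separating the summand $\id$ of $X$ gives $P=\delta^{-1}+(1-\delta^{-1})P'$, where $P'$ is the contraction built in the same way from $\bigoplus_tR_t$. Expand $P^k$ by the binomial theorem. Then $\|P^{k+1}-P^k\|$ is at most the $\ell^1$ distance between two consecutive binomial distributions, which tends to $0$. Since $P$ is a contraction, $\ker(1-P)=\ker(1-P^*)$, and the orthogonal complement of this space is the closed range of $1-P^*$. It follows that
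\begin{equation}\label{ergodic}
(P^*)^k\to\Pi\quad\text{strongly},
\end{equation}
where $\Pi$ is the projection onto $\ker(1-P)$.

\emph{Step 2: from the relative commutant to fields.} Let $z\in\cA(y)'\cap\cA(Ly)$, and let $z_n$ be its conditional expectation onto $\End(X^nLy)$. Write $Y=X^ny=\bigoplus_xK_x\otimes x$, and let $\Omega_n$ be its support. The element $u^{(n)*}z_nu^{(n)}$ of $\End(LY)$ commutes with $L(\End(Y))$. Since $LY=\bigoplus_xK_x\otimes Lx$, this commutant is $\bigoplus_{x\in\Omega_n}1\otimes\End(Lx)$. So there is a unique field $f^n$, vanishing outside $\Omega_n$, such that
$$z_n=u^{(n)}f^n_Yu^{(n)*}.$$
Every $f^n_x$ has operator norm at most $\|z\|$. By Corollary \ref{summable}, the sequence $(f^n)$ is bounded in $\cH$.

We claim that $f^n=Pf^{n+1}$ on $\Omega_n$. Conjugating $z_{n+1}$ by $X(u^{(n)})^*$ gives $k_Y$, where $k=j_0f^{n+1}$. For $h\in\End(LY)$, let $h_x\in\End(Lx)$ be the partial trace over $K_x$ of the diagonal block of $h$ on $K_x\otimes Lx$. Then
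\begin{align*}
\Tr\big(k_YX(h)\big)&=\sum_x\Tr\big(k_xX(h_x)\big)\\
&=\sum_x\Tr\big(X((j_1^*k)_xh_x)\big)=\Tr\big(X((j_1^*k)_Yh)\big).
\end{align*}
So the conditional expectation of $k_Y$ onto $\End(LY)$ is $(Pf^{n+1})_Y$. The conditional expectation of $z_{n+1}$ is $z_n$, and the claim follows.

The values of $Pf$ on $\Omega_n$ depend only on the values of $f$ on $\Omega_{n+1}$. So we may iterate, and $f^n=P^{m-n}f^m$ on $\Omega_n$ for all $m\geq n$.

\emph{Step 3: the limit.} Choose a subsequence along which $\Pi f^m$ converges weakly, say to $f$. Then $Pf=f$, so $f$ is flat. If $g\in\cH$ vanishes outside $\Omega_n$, then by \eqref{ergodic} and the boundedness of $(f^m)$,
$$\langle f^n,g\rangle=\langle f^m,(P^*)^{m-n}g\rangle\longrightarrow\langle f,g\rangle$$
along the subsequence. Hence $f^n=f$ on $\Omega_n$. So $z_n=X^n(f_y)$ for every $n$, and $z=f_y$.
\end{proof}

\begin{Corollary}\label{factor}
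Each $\cA(y)$ is a hyperfinite II$_1$ factor.
\end{Corollary}

\begin{proof}
Theorem \ref{compactness} for the empty word says that the center is trivial. Minimal projections of $\End(X^ny)$ have trace at most $\delta^{-n}/\Tr_y(1)$, so $\cA(y)$ is infinite dimensional. It is finite and hyperfinite by construction.
\end{proof}

\subsection{The Jones tower}

Let $V=L_\omega$ for a word $\omega$ of length $k$, and let $\bar V$ be the functor of the reversed word. Nesting the fields $r_s$ gives a flat isometry $r_V:\id\to\bar VV$.

\begin{Lemma}\label{tower}
For every non-zero $y$,
$$\cA(y)\subset\cA(Vy)\subset\cA(\bar VVy)$$
is a basic construction, with Jones projection $e=(r_Vr_V^*)_y$. The index is $\ph^{2k}$.
\end{Lemma}

\begin{proof}
Call the three factors $N\subset M\subset M_1$. Put $Y=X^ny$. After conjugating by $u^{(n)}$, their $n$th finite-dimensional subalgebras become
$$\End(Y)\subset\End(VY)\subset\End(\bar VVY),$$
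included by applying $V$ and $\bar V$. By flatness, $e$ becomes $(r_Vr_V^*)_Y$.

For $g\in\End(VY)$ put $E(g)=r_V^*\bar V(g)r_V$. This map is $\End(Y)$-bimodular by naturality of $r_V$, and it preserves traces by \eqref{partial}. So it is the conditional expectation onto $\End(Y)$. Also $e$ commutes with $\End(Y)$, and $ege=E(g)e$. The last equation determines $E(g)$, so these expectations are compatible as $n$ grows. Hence $e\in N'$ and $ege=E_N(g)e$ for all $g\in M$.

By Frobenius reciprocity, every morphism $Y\to\bar VVY$ has the form $\bar V(g)r_V$. So $\End(\bar VVY)e=\End(VY)e$. This has two consequences. First, $Me$ is dense in $L^2(M_1)e$. Second, the weakly closed span of $MeM$ is a non-zero ideal of the factor $M_1$, so $M$ and $e$ generate $M_1$.

Since $N$ is a factor, $\tr(eg^*ge)=\tr(e)\tr(g^*g)$ for $g\in M$. So $ge\mapsto\tr(e)^{1/2}g$ extends to a unitary $L^2(M_1)e\to L^2(M)$. It intertwines the actions of $M$ and carries $e$ to the Jones projection $e_N$. Thus $M_1\cong\langle M,e_N\rangle$, and $[M:N]=\tr(e)^{-1}=\ph^{2k}$.
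\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, parts (1)--(3)]
Let $w=s_1\cdots s_k$ be reduced, let $V=\rho_w$, and let $y$ be the vertex $1$. Put $N=\cA(y)$ and $M=\cA(Vy)$. These are hyperfinite II$_1$ factors by Corollary \ref{factor}. By Lemma \ref{tower}, each step in
$$\cA(y)\subset\cA(L_{s_k}y)\subset\cA(L_{s_{k-1}}L_{s_k}y)\subset\cdots\subset\cA(Vy)$$
has index $\ph^2$. This proves (1).

Lemma \ref{tower} also shows that the Jones tower of $N\subset M$ is
$$\cA(y)\subset\cA(Vy)\subset\cA(\bar VVy)\subset\cA(V\bar VVy)\subset\cdots.$$
By Theorem \ref{compactness}, the relative commutant of any term in any later term is the endomorphism algebra in $\cC$ of the corresponding alternating product of $V$ and $\bar V$. The inclusions between these algebras are given by tensoring with identities, and the Jones projections come from the duality of $V$ and $\bar V$. So the standard invariant of $N\subset M$ is that of the object $V$ of $\cC$. In particular $N'\cap M=\End_\cC(\rho_w)=\mathbb C$.

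The standard invariant determines the categories of $N$-$N$ and $M$-$M$ bimodules (see \cite{Bisch,PV}). Up to the convention for the order of tensor products, they are the full subcategories of $\cC$ generated by $\bar VV$ and $V\bar V$. Reversing that order only relabels $\rho_x$ as $\rho_{x^{-1}}$.

Both subcategories are all of $\cC$. Indeed, put $U_j=\rho_{s_1}\cdots\rho_{s_{j-1}}$. Then $V\bar V$ contains $U_j\rho_{s_j}\bar U_j$, and $\bar U_j(U_j\rho_{s_j}\bar U_j)U_j$ contains $\rho_{s_j}$. By induction on $j$, the subcategory generated by $V\bar V$ contains every $\rho_{s_j}$, and hence every $\rho_s$. The same argument applies to $\bar VV$. Now (2) is Theorem \ref{fusion}, and (3) follows from Corollary \ref{hasT} and Section \ref{T}.
\end{proof}

\section{Comparison with groups and $q$-deformations}\label{others}

The categories of \cite{BP,AV,VV} have infinitely many simple objects of integer dimension, and those of \cite{Arano,PV,CJones} are representation categories of $q$-deformations. A tensor product or free product involving one of them contains it as a full subcategory. Part (4) of Theorem \ref{main} therefore separates our subfactors from all of these, even up to Morita equivalence. It follows from a restriction on dimensions.

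\begin{Lemma}\label{dims}
Let $\cD$ be Morita equivalent to $\cC$. There are a finite set $\Sigma\subset(0,\infty)$, a constant $C$, and a relation between simple objects $Y$ of $\cD$ and elements $x\in W$, with the following properties. Each $Y$ is related to at least one and at most $C$ elements $x$, and vice versa. If $Y$ is related to $x$, then $d_\cD(Y)\in\ph^{\ell(x)}\Sigma$.
\end{Lemma}

\begin{proof}
We may take $\cD$ to be the category of bimodules over a connected Q-system $Q\in\cC$. Then $d_\cD(Y)=d(Y)/d(Q)$, where $d(Y)$ is the dimension of the underlying object of $\cC$. Relate $Y$ to $x$ if this object contains $\rho_x$. By Frobenius reciprocity, this happens exactly when $Y$ is a sub-bimodule of $Q\otimes\rho_x\otimes Q$.

Suppose the constituents of $Q$ have length at most $m$. By \eqref{hecke}, the constituents of $Q\otimes\rho_x\otimes Q$ have length within $2m$ of $\ell(x)$. Comparing dimensions, there are at most $C=d(Q)^2\ph^{2m}$ of them, counted with multiplicity. This bounds the number of simple sub-bimodules, and also the number of constituents of each. It leaves only finitely many possible values for $d(Y)/\ph^{\ell(x)}$.
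\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, part (4)]
No non-zero power of $\ph$ is rational. So for each $\sigma\in\Sigma$ there is at most one integer $n$ for which $\sigma\ph^n$ is rational. Only finitely many elements of $W$ have a given length. By Lemma \ref{dims}, only finitely many simple objects of $\cD$ have rational dimension.

Now suppose $\Rep(K_q)$ is a full subcategory of $\cD$. Take a non-zero dominant weight $\mu$ of $K$. The simple object with highest weight $n\mu$ has dimension
$$d_n=\prod_{\alpha>0}\frac{[(n\mu+\varrho,\alpha)]_q}{[(\varrho,\alpha)]_q},$$
where $\varrho$ is half the sum of the positive roots and $[t]_q$ is the quantum number. The function $t\mapsto\log[t]_q$ is increasing and strictly concave for $t>0$. So the ratios $d_{n+1}/d_n$ are strictly decreasing and greater than $1$. This gives infinitely many points of $\ph^{\mathbb Z}\Sigma\Sigma^{-1}$ in the interval $[1,d_1]$, which is impossible.
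\end{proof}

This argument uses only dimensions, so it also excludes twists of $\Rep(K_q)$ by a $3$-cocycle.

\begin{Corollary}
The subfactors given by the diagrams $\tilde A_n$, $n\geq2$, have pairwise Morita inequivalent bimodule categories.
\end{Corollary}

\begin{proof}
The group $W$ of type $\tilde A_n$ contains $\mathbb Z^n$ with finite index. By Lemma \ref{dims}, in any category Morita equivalent to $\cC$ the number of simple objects of dimension at most $\ph^m$ grows like $m^n$. This determines $n$.
\end{proof}

Our method has two limits. We do not know whether these standard invariants can be obtained from finite-dimensional commuting squares. Also, Section \ref{hyperfinite} needs $\sum_x\ph^{-2\ell(x)}$ to converge, and for graphs where this sum diverges we do not know whether $\cC$ is realized over $R$.

\end{document}
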